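\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frk}{\mathfrak k}
\newcommand{\frn}{\mathfrak n}
\newcommand{\frp}{\mathfrak p}
\newcommand{\frs}{\mathfrak s}
\newcommand{\fru}{\mathfrak u}
\newcommand{\caA}{\mathcal A}
\newcommand{\caB}{\mathcal B}
\newcommand{\caF}{\mathcal F}
\newcommand{\caG}{\mathcal G}
\newcommand{\caO}{\mathcal O}
\newcommand{\caP}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\mic}{\mathrm{mic}}
\newcommand{\ms}{\mathrm{SS}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}

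\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[$p$-adic polynomials and real groups]{$p$-adic Kazhdan-Lusztig polynomials and composition series for all real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi=\phi_0|\cdot|^\nu$ be a Langlands parameter for a real reductive group, with $\phi_0$ tempered, and let $H$ be the centralizer of $\phi_0$. To each $p$-adic parameter $\tau$ for $(H,\nu)$ we attach a canonical semisimple representation $\Theta(\tau)$ on the real side. We prove that a representation induced from a twisted Arthur packet decomposes into the $\Theta(\tau)$ according to Lusztig's $p$-adic Kazhdan-Lusztig polynomials, provided an archimedean $L$-factor and its $p$-adic counterpart have poles of equal order at $s=1$. Under the same condition, $\Theta$ carries $p$-adic micro-packets onto real ones. The type, the real form and the local systems are arbitrary, and every real Arthur packet is covered. An example for $\GL(12)$ shows that the condition cannot be dropped.
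\end{abstract}

\maketitle

\section{introduction}

Our main result, Theorem \ref{t:main}, shows that the Kazhdan-Lusztig polynomials of $p$-adic groups govern composition series for every real reductive algebraic group, in an explicit region around its Arthur packets. The comparison involves no choices. It applies to exceptional groups, to nonsplit forms, and to local systems of any rank.

To describe it, let $G$ be the complex dual group and let $\phi$ be a real Langlands parameter. Write $\phi(w)=\phi_0(w)|w|^\nu$ with $\phi_0$ bounded and $\nu$ hyperbolic. Let $H$ and $L$ be the centralizers of $\phi_0$ and $\phi$. Then $L$ has finitely many orbits on the eigenspaces $\frh(\pm1)$ of $\ad(\nu)$. The intersection cohomology of their closures is recorded by polynomials $P_{\alpha,\beta}$, which give multiplicities in standard modules for the $p$-adic group with dual group $H$ \cite{lu1,lu2}.

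The orbits on $\frh(1)$ also have a meaning over $\R$. They classify the Arthur parameters, bounded or not, whose Langlands parameter is $\phi$. An orbit together with a local system, say $\alpha$, therefore determines a representation $I(\alpha)$, parabolically induced from an isotypic part of a twisted Arthur packet. Standard representations are one extreme case, and Arthur packets are the other. For each $p$-adic parameter $\tau$ on $\frh(-1)$, with Fourier transform $\hat\tau$ on $\frh(1)$, we define a semisimple representation $\Theta(\tau)$, and we prove
\begin{equation}\label{e:intro}
[I(\alpha)]=\sum_\tau P_{\alpha,\hat\tau}(1)\,[\Theta(\tau)].
\end{equation}
This is the value at $1$ of an identity of polynomials.

Comparisons of this kind begin with Zelevinsky \cite{z2} and Ciubotaru-Trapa \cite{ct} for $\GL(n)$; see also \cite{cw}. The closest earlier work is that of Barchini and Trapa \cite{bt}. For split groups and $\phi_0=1$, they embed $L$ orbits on $\frg(-1)$ into orbits of a symmetric subgroup on a flag variety. Their embedding depends on an ordering, requires a hypothesis that fails in exceptional groups, and cannot reach local systems of rank greater than one. Deng, Huang, Xu and Zhao \cite{dhxz} compare real unitary groups with $p$-adic symplectic and orthogonal groups. For general real groups, Oda \cite{oda} constructs functors out of modules for a graded Hecke algebra by means of radial parts. In place of an embedding, we use a projection from a transverse slice onto $\frh(-1)$. This projection always exists, and it recovers the matchings of \cite{bt} for all orderings at once (Remark \ref{r:bt}).

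There is one hypothesis in \eqref{e:intro}. A Gamma factor has infinitely many real poles, while an Euler factor has only one, and we require that the extra poles do not occur at $s=1$ (Definition \ref{d:bal}). This holds for every bounded Arthur parameter. It also holds when the twisting exponent is less than $3/2$ on all roots, and $3/2$ improves to $3$ in the setting of \cite{bt}. Some hypothesis is necessary: Section \ref{s:gl12} shows that for $\GL(12,\C)$ no choice of representations $\Theta(\tau)$ makes \eqref{e:intro} true for all $\alpha$. Note also that $\Theta(\tau)$ can be reducible or zero, as already happens for isotypic parts of Arthur packets. Our results concern composition series, and we do not construct a functor.

Finally, $\Theta$ respects microlocal multiplicities. Section \ref{s:abv} draws the consequences for packets. These include the comparison of real and $p$-adic special unipotent packets proposed at the end of \cite{bt}.

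\section{matching of parameters}\label{s:par}

Let $G$ be a complex connected reductive group, and let $G^\Gamma$ be an $L$-group with identity component $G$. Fix a nondegenerate $G^\Gamma$ invariant symmetric form $\langle\,,\rangle$ on $\frg$. Write $W_\R=\C^\times\cup j\C^\times$, with $|z|=z\bar z$ and $|j|=1$.

Fix a Langlands parameter $\phi:W_\R\to G^\Gamma$. Following \cite[Chapters 5, 6]{abv}, write $\phi(e^t)=\exp(t\lambda+\bar t\mu)$ and $y=\exp(\pi i\lambda)\phi(j)$. Then $y^2=\exp(2\pi i\lambda)$. So $\theta=\Ad(y)$ is an involution of the centralizer $G(\lambda)$ of $y^2$, and $\theta\lambda=\mu$. Let $K$ be its full group of fixed points, and write $\frg(\lambda)=\frk\oplus\frs$ for the eigenspace decomposition. The joint eigenspaces of $\ad(\lambda)$ and $\ad(\mu)$ give a bigrading
\[
\frg(\lambda)=\bigoplus_{a,b\in\Z}\frg_{a,b},\qquad \theta\frg_{a,b}=\frg_{b,a}.
\]
Set $\fru=\bigoplus_{a>0}\frg_{a,b}$, $P=Z_G(\lambda)\exp(\fru)$ and $\caP=G(\lambda)/P$. The $K$ orbits on $\caP$ are classes of Langlands parameters, and the base point corresponds to $\phi$.

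We also fix a connected finite central cover of $G$. Equivariant sheaves and component groups for a subgroup of $G$ always refer to its preimage. The trivial cover accounts for the pure inner forms of the quasisplit group, and every real form in the inner class appears for some cover \cite[Chapter 10]{abv}. A representation will mean a formal direct sum of representations of the resulting strong real forms.

Let $\nu$ be the hyperbolic part of $(\lambda+\mu)/2$. It is fixed by $\phi(W_\R)$, and $\phi_0(w)=\phi(w)|w|^{-\nu}$ is bounded. Set
\[
H=Z_G(\phi_0),\qquad L=Z_G(\phi)=Z_H(\nu)\subset K\cap P.
\]
Let $\frh(c)$ be the $c$-eigenspace of $\ad(\nu)$ on $\frh$. Since $\nu$ acts on $\frg_{a,b}$ by $(a+b)/2$, and $\phi(j)$ acts on $\frg_{a,a}$ by $(-1)^a\theta$, we have
\[
\frh(1)=\frg_{1,1}\cap\frs,\qquad \frh(-1)=\frg_{-1,-1}\cap\frs.
\]

\begin{definition}
Set $\bar\frn=\bigoplus_{a,b<0}\frg_{a,b}$ and $S=\bar\frn\cap\frs$. Then $S=\frh(-1)\oplus S'$, where the eigenvalues of $\nu$ on $S'$ are at most $-3/2$. Define $L$ equivariant maps
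\[
\caP\xleftarrow{\ \sigma\ }S\xrightarrow{\ \pr\ }\frh(-1)
\]
by letting $\sigma(x)=\exp(x)P$ and letting $\pr$ be the projection along $S'$.\qed
\end{definition}

Given $\xi\in\frh(1)$, the graded Jacobson-Morozov theorem provides a homomorphism $\iota:\SL(2,\C)\to H$ with nilpositive element $\xi$ and neutral element $h_\xi\in\frh(0)$. The hyperbolic element $\nu_\xi=\nu-h_\xi/2$ commutes with $\iota$. Put
\begin{equation}\label{e:psi}
\psi(w,g)=\phi_0(w)\,|w|^{\nu_\xi}\,\iota(g).
\end{equation}
This is an Arthur parameter, bounded exactly when $\nu_\xi=0$, and its Langlands parameter is $\phi$. In this way the $L$ orbits on $\frh(1)$ correspond to all such Arthur parameters. The centralizer $Z_G(\psi)$ is a Levi factor of $Z_L(\xi)$, so the two groups have the same component group $A_\psi$.

We use a superscript $\xi$ for the kernel of $\ad(\xi)$.

\begin{definition}\label{d:bal}
The element $\xi\in\frh(1)$ is \emph{balanced} if $S^\xi=\frh(-1)^\xi$, or equivalently if $\ad(\xi)$ is injective on $S'$. The balanced elements form an $L$ stable Zariski open set.\qed
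\end{definition}

\begin{remark}
The group $W_\R$ acts on $\frg^\xi$ through $\phi$. A two-dimensional summand with exponents $(a,b)$, $a-b>0$, has $L$-factor $\Gamma_\C(s+a)$. A summand $|\cdot|^a\mathrm{sgn}^\epsilon$ has $L$-factor $\Gamma_\R(s+a+\epsilon)$. In either case there is a pole at $s=1$ exactly when the summand meets $S$, and it then meets $S$ in a line. So $\dim S^\xi$ is the order of the pole of $L(s,\frg^\xi)$ at $s=1$. Likewise $\dim\frh(-1)^\xi$ is the order of the pole of the Euler factor $\det(1-q^{-s-\ad\nu}\,|\,\frh^\xi)^{-1}$. Thus $\xi$ is balanced if and only if these orders agree.\qed
\end{remark}

\begin{lemma}\label{l:weights}
The eigenvalues of $\nu_\xi$ are at most $-1$ on $S^\xi$, and at most $-3/2$ on $(S')^\xi$.
\end{lemma}
\begin{proof}
These bounds hold for $\nu$, and the eigenvalues of $h_\xi$ on $\frg^\xi$ are nonnegative.
\end{proof}

\begin{example}\label{ex:arthur}
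By Lemma \ref{l:weights}, $\xi$ is balanced if all eigenvalues of $\ad(\nu_\xi)$ are less than $3/2$. In particular, every bounded Arthur parameter of every real group arises from a balanced $\xi$.\qed
\end{example}

\begin{example}\label{ex:split}
Take the split inner class and $\phi(w)=|w|^\lambda$ with $\lambda$ hyperbolic. For integral $\lambda$, this is the setting of \cite{bt}. Here $H=G$, $\nu=\lambda$, and
\[
S=\frg(-1)\oplus\frg(-3)\oplus\frg(-5)\oplus\cdots.
\]
As in Lemma \ref{l:weights}, $\xi$ is balanced if all eigenvalues of $\ad(\nu_\xi)$ are less than $3$. In the two-step case of \cite[Section 5]{bt} we have $S'=0$, and every $\xi$ is balanced.\qed
\end{example}

\begin{example}
In Example \ref{ex:split}, let $G$ be of type F4, and let $2\lambda$ be the neutral element for F4(a3). The method of \cite{bt} does not apply here \cite[Example 2.6]{bt}. An element $\xi$ of $\frg(1)\simeq\C^2\otimes\mathrm{Sym}^2\C^3$ is a pair of ternary quadratic forms. The map $\ad(\xi)$ from $S'=\frg(-3)\simeq\C^2$ to $\frg(-2)\simeq\mathrm{Sym}^2\C^3$ is the one defined by this pair. So $\xi$ is balanced exactly when the two forms are linearly independent. This excludes only four orbits, and it includes the open orbit, where $A_\psi$ is the symmetric group on four letters.\qed
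\end{example}

\section{statement of main results}

\subsection{Notation}\label{s:not}
Sheaves have complex coefficients, functors are derived, and $\ms$ denotes microsupport \cite{ks}. We identify a complex covector with its real part.

If a group $J$ acts on $X$ with finitely many orbits, $\Xi(J,X)$ denotes the set of pairs consisting of an orbit and an irreducible equivariant local system on it. For $\gamma\in\Xi(J,X)$, let $d(\gamma)$ be the dimension of the orbit, let $\per(\gamma)$ be the simple perverse sheaf, and set $\IC(\gamma)=\per(\gamma)[-d(\gamma)]$. Let $m^\mic_Q$ be the multiplicity of the conormal bundle to an orbit $Q$ in a characteristic cycle.

We write elements of $\Xi(L,\frh(1))$ as $\alpha=(\xi,\rho)$, with $\rho$ an irreducible representation of $A_\psi$. The $p$-adic Kazhdan-Lusztig polynomials, normalized as Laurent polynomials, are
\[
P_{\alpha,\beta}(v)=\sum_i\,[H^i(\per(\beta)_\xi):\rho]\,v^i .
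\]
Put $d=\dim\frh(1)$. An $L$ equivariant complex $\caA$ on $\frh(-1)$ is conic, and its Fourier transform has stalks
\begin{equation}\label{e:ft}
\FT(\caA)_\xi=R\Gamma_c\bigl(\{x\mid\re\langle\xi,x\rangle\le0\},\caA\bigr)[d].
\end{equation}
This stalk is zero if $(0,\xi)\notin\ms(\caA)$. Moreover $\FT(\per(\tau))=\per(\hat\tau)$ for a bijection $\tau\mapsto\hat\tau$ from $\Xi(L,\frh(-1))$ to $\Xi(L,\frh(1))$. See \cite[Sections 3.7, 5.5, 10.3]{ks}.

Each $\gamma\in\Xi(K,\caP)$ parametrizes an irreducible representation $\pi(\gamma)$ \cite[Theorem 10.4]{abv}. We use three known facts about this parametrization.

First, $\IC(\gamma)$ is \emph{even}: its cohomology sheaves vanish in odd degrees (\cite{lv}, \cite[Chapter 16]{abv}).

Second, fix $\xi$ and let $M^\Gamma$ be the centralizer of $\nu_\xi$ in $G^\Gamma$. It contains the images of $\phi$ and $\psi$, and it is the $L$-group of a Levi factor of a real parabolic subgroup. Objects defined using $M^\Gamma$ carry a subscript $M$. In the Grothendieck group of $K_M$ equivariant sheaves,
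\begin{equation}\label{e:ind}
[\IC(\gamma)|_{\caP_M}]=\sum_{\gamma'\in\Xi(K_M,\caP_M)}[\Ind\pi(\gamma'):\pi(\gamma)]\;[\IC(\gamma')],
\end{equation}
where $\Ind$ is normalized parabolic induction. This is the duality of \cite[Theorem 1.24]{abv}, combined with the compatibility of standard representations with induction; see also \cite[Section 4]{aimv}.

Third, $\psi$ is a bounded Arthur parameter for $M^\Gamma$ twisted by the central character $|w|^{\nu_\xi}$. The covector $\xi$ is a generic conormal vector at the base point of $\caP_M$. The normal Morse group of $\per(\gamma')$ there is a representation $\chi_\psi(\gamma')$ of $A_\psi$. By definition, the twisted Arthur packet consists of the $\pi(\gamma')$ with $\chi_\psi(\gamma')\ne0$ \cite[Chapters 22, 24]{abv}. For $\alpha=(\xi,\rho)$, we set
\[
\pi_M(\psi,\rho)=\bigoplus_{\gamma'}[\chi_\psi(\gamma'):\rho]\;\pi(\gamma'),\qquad I(\alpha)=\Ind\pi_M(\psi,\rho).
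\]

\subsection{Statement of Main Results}
The map $K\times S\to\caP$ sending $(k,x)$ to $k\sigma(x)$ is smooth. Indeed, it is smooth at $(1,0)$ because $\frg(\lambda)=\frk+\frp+S$, and the subgroup $\exp(\R\nu)$ of $L$ contracts $S$ to $0$. Hence, for $\gamma\in\Xi(K,\caP)$,
\[
\caF_\gamma=\sigma^*\per(\gamma)[\dim S-\dim\caP]
\]
is a pure $L$ equivariant perverse sheaf. Define
\[
\pr_{!*}\caF_\gamma=\mathrm{image}\bigl({}^pH^0(\pr_!\caF_\gamma)\to{}^pH^0(\pr_*\caF_\gamma)\bigr).
\]
Since $\pr_!$ does not raise weights and $\pr_*$ does not lower them, this image is pure, and hence semisimple \cite{bbd,saito}. We may therefore define integers $m(\gamma,\tau)\ge0$ and representations $\Theta(\tau)$ by
\begin{equation}\label{e:theta}
\pr_{!*}\caF_\gamma=\bigoplus_{\tau\in\Xi(L,\frh(-1))}m(\gamma,\tau)\,\per(\tau),\qquad
\Theta(\tau)=\bigoplus_{\gamma}m(\gamma,\tau)\,\pi(\gamma).
\end{equation}
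These depend only on $\phi$. Finally, for $\alpha=(\xi,\rho)$ set
\begin{gather*}
W_\xi(\caF)=R\Gamma_c\bigl(\{x\in S\mid\re\langle\xi,x\rangle\le0\},\caF\bigr),\\
P^\R_{\alpha,\gamma}(v)=\sum_i\,[H^{i+d}W_\xi(\caF_\gamma):\rho]\,v^i .
\end{gather*}
When $\xi=0$, the complex $W_\xi(\caF_\gamma)$ is the costalk at $0$. In that case $P^\R_{\alpha,\gamma}$ is a Kazhdan-Lusztig-Vogan polynomial, up to normalization.

\begin{theorem}\label{t:main}
Let $\phi$ be any Langlands parameter for any $L$-group over $\R$. Fix $\gamma\in\Xi(K,\caP)$ and $\alpha=(\xi,\rho)\in\Xi(L,\frh(1))$.
\begin{enumerate}
\item[(a)] The multiplicity of $\pi(\gamma)$ in $I(\alpha)$ is $P^\R_{\alpha,\gamma}(1)$.
\item[(b)] If $\xi$ is balanced, then
\begin{equation}\label{e:mainp}
P^\R_{\alpha,\gamma}(v)=\sum_\tau m(\gamma,\tau)\,P_{\alpha,\hat\tau}(v).
\end{equation}
Consequently, in the Grothendieck group of representations,
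\begin{equation}\label{e:mainc}
[I(\alpha)]=\sum_\tau P_{\alpha,\hat\tau}(1)\,[\Theta(\tau)].
\end{equation}
\item[(c)] Let $\caO$ be an $L$ orbit on $\frh(-1)$ that has a balanced conormal vector, and let $Q_\caO=K\cdot\sigma(\caO)$. Then
\begin{equation}\label{e:mainm}
m^\mic_{Q_\caO}(\per(\gamma))=\sum_\tau m(\gamma,\tau)\,m^\mic_\caO(\per(\tau)).
\end{equation}
\end{enumerate}
\end{theorem}

\noindent The proof occupies Section \ref{s:proof}. We first comment on the statement.

\begin{remark}\label{r:padic}
Suppose $H$ is connected. By \cite{lu1}, the integers $P_{\alpha,\beta}(1)$ are the multiplicities in standard unipotent modules for the $p$-adic groups with dual group $H$. The Fourier transform realizes Aubert duality, up to conventions about contragredients \cite{em,ao}. So the coefficients in \eqref{e:mainc} are the multiplicities in the Aubert dual of a standard module. That dual is induced from a twisted anti-tempered packet, and it is the $p$-adic counterpart of $I(\alpha)$.

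Since the balanced set is open, only those $\hat\tau$ that lie on balanced orbits occur in \eqref{e:mainc}. The matrix of coefficients is unitriangular, so inverting it gives a character formula for these $\Theta(\tau)$. In other words, the $p$-adic formula for an irreducible character, applied to the real representations $I(\alpha)$, produces the character of an actual representation.\qed
\end{remark}

\begin{remark}\label{r:bt}
In Example \ref{ex:split}, suppose $\lambda$ is integral, $K$ is connected, and a truncated exponential $\epsilon$ as in \cite[Definition 2.2]{bt} exists. Put $\bar N=\exp\bar\frn$. Under the identification $(K\cap\bar N)\backslash\bar N\simeq S$, the map $\epsilon$ becomes a section of $\pr$. If $\gamma$ lies on the orbit $K\cdot\epsilon(\caO)$, then $\caF_\gamma$ is supported on this section by \cite[Corollary 4.4]{bt}. Hence $\pr_{!*}\caF_\gamma=\per(\varphi(\gamma))$, where $\varphi$ is the map of \cite[Theorem 3.1]{bt}. Thus the maps $\varphi$ for the various orderings are all restrictions of the one matrix $m(\gamma,\tau)$.\qed
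\end{remark}

\section{proof of theorem \ref{t:main}}\label{s:proof}

The map $\pr$ is not proper in general, so the decomposition theorem does not apply to it. We will show that $\pr$ behaves like a proper map in balanced cotangent directions. Achar and Henderson \cite{ah} use a similar projection in the affine Grassmannian, in a case where it is finite. Deducing purity from homogeneity and a compact critical locus is an idea found in \cite{dmss}.

\subsection{Preliminary Results}
The varieties $\sigma^{-1}(Q)$, for $Q$ a $K$ orbit, stratify $S$. The union $\Lambda\subset T^*S$ of their conormal bundles is closed, and it contains every $\ms(\caF_\gamma)$. We identify $S^*$ with $\fru\cap\frs$, so that $\frh(1)$ is the annihilator of $S'$.

\begin{lemma}\label{l:crit}
For $x\in S$ and $\xi\in\frh(1)$, we have $(x,\xi)\in\Lambda$ if and only if $[x,\xi]=0$.
\end{lemma}
\begin{proof}
Put $n=\exp(x)$ and $\bar N=\exp\bar\frn$. The conormal space to the $K$ orbit at $nP$ is $\frs\cap\Ad(n)\fru$. Since $\xi$ annihilates $[\bar\frn,\bar\frn]$, the function $\langle\xi,\log(\cdot)\rangle$ is an additive character of $\bar N$. Multiplication $(K\cap\bar N)\times\exp(S)\to\bar N$ is an isomorphism, and $\frs$ annihilates $\frk$. It follows that $(x,\xi)\in\Lambda$ if and only if some $\eta\in\frs\cap\Ad(n)\fru$ agrees with $\xi$ as a functional on $\bar\frn$. If $[x,\xi]=0$, we may take $\eta=\xi$.

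Conversely, suppose such an $\eta$ exists. Set
\[
A=\bigoplus_{a\le0}\frg_{a,b},\qquad B=\theta A=\bigoplus_{b\le0}\frg_{a,b}.
\]
Both are $\bar N$ stable, $\bar\frn^\perp=A+B$, and $\Ad(n^{-1})\xi-\xi\in A\cap B$. Let $\zeta=\eta-\xi\in A+B$, and consider
\[
\omega=\Ad(n^{-1})\eta-\xi=\Ad(n^{-1})\zeta+\bigl(\Ad(n^{-1})\xi-\xi\bigr).
\]
This element lies in $\fru\cap(A+B)$, which is contained in $B$. Hence $\zeta\in B$, and so $\zeta=-\theta\zeta\in A$. Then $\omega\in\fru\cap A=0$, that is, $\eta=\Ad(n)\xi$. Applying $-\theta$ gives $\eta=\Ad(n^{-1})\xi$. Thus $\exp(2x)$ fixes $\xi$. Since $x$ is nilpotent, $[x,\xi]=0$.
\end{proof}

Let $t>0$ act on $S$ by $t\cdot x=\Ad(t^{-\nu})x$. We call this action \emph{dilation}, and write $E$ for its vector field. All its weights are positive, and the weight on $\frh(-1)$ is $1$. Dilation preserves the strata. So it preserves $\Lambda$, and every covector in $\Lambda$ annihilates $E$.

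\subsection{Direct images in balanced directions}
Let $\Omega\subset\frh(-1)\times\frh(1)=T^*\frh(-1)$ be the open set where the second coordinate is balanced. Write $\caF=\caF_\gamma$.

\begin{prop}\label{p:proper}
The cone of $\pr_!\caF\to\pr_*\caF$ has microsupport disjoint from $\Omega$. Moreover, let $(x_0,\xi)\in\Omega$, and let $g$ be holomorphic near $x_0$ with $g(x_0)=0$ and $dg(x_0)=\xi$. Then
\begin{equation}\label{e:morse}
\bigl(R\Gamma_{\re g\ge0}\,\pr_!\caF\bigr)_{x_0}\simeq\bigl(R\Gamma_{\re g\circ\pr\ge0}\,\caF\bigr)_{x_0}.
\end{equation}
\end{prop}
\begin{proof}
We may assume $S'\neq0$. Let $x_c$ be the component of $x\in S$ of dilation weight $c$. Choose Hermitian norms, and set $r(x)=\sum_{c>1}\|x_c\|^{2N/c}$, where $N$ is chosen so that every $N/c$ is a positive integer. Then $r$ is a real polynomial, it is proper on $S'$, and $Er=2Nr$.

Choose a compact neighborhood $U\times V\subset\Omega$ of $(x_0,\xi)$. We claim that for some $R>0$,
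\begin{equation}\label{e:far}
(x,\eta+c\,dr_x)\notin\Lambda\quad\text{whenever }\ \pr(x)\in U,\ \ r(x)\ge R,\ \ \eta\in V,\ \ c\in\R.
\end{equation}
If not, take counterexamples $(x_n,\eta_n,c_n)$ with $r(x_n)\to\infty$. Choose $t_n\to0$ so that $z_n=t_n\cdot x_n$ has $r(z_n)=1$. Then $\pr(z_n)\to0$. Since $\Lambda$ is conic and stable under dilation, $(z_n,\eta_n+c_n'\,dr)\in\Lambda$ for some real $c'_n$. Pairing with $E$ gives
\[
\re\langle\eta_n,\pr(z_n)\rangle+2Nc_n'=0,
\]
so $c_n'\to0$. A subsequence therefore converges to a point $(z,\eta)\in\Lambda$ with $z\in S'$, $r(z)=1$ and $\eta$ balanced. This contradicts Lemma \ref{l:crit}, and \eqref{e:far} follows.

For an interval $J$, let $\caF_J$ be the restriction of $\caF$ to $r^{-1}(J)$, extended by zero. Where $r>0$, no nonzero multiple of $dr$ lies in $\Lambda$, because $Er\ne0$. So if $J\subset[R,\infty)$, then $\ms(\caF_J)\subset\Lambda+\R\,dr$ by \cite[Proposition 5.4.14]{ks}. If $J$ is also bounded, then $\pr$ is proper on the support of $\caF_J$. In that case \cite[Proposition 5.4.4]{ks} and \eqref{e:far} show that $\ms(\pr_*\caF_J)$ misses $U\times V$. Now
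\[
\pr_!\caF_{[R,\infty)}=\operatorname*{hocolim}_n\pr_*\caF_{[R,n)},\qquad
\pr_*\caF_{[R,\infty)}=\operatorname*{holim}_n\pr_*\caF_{[R,n]}.
\]
The microsupport of a sum or product lies in the closure of the union of the microsupports \cite[Proposition 5.1.1, Exercise V.7]{ks}. So both of these complexes have microsupport missing the interior of $U\times V$.

Consider the triangle $\caF_{[0,R)}\to\caF\to\caF_{[R,\infty)}$. The functors $\pr_!$ and $\pr_*$ agree on its first term, and the first assertion follows.

The same triangle lets us replace $\pr_!\caF$ by $\pr_*\caF_{[0,R)}$ on the left side of \eqref{e:morse}. By proper base change, that side is the cohomology of $\pr^{-1}(x_0)$ with coefficients in $R\Gamma_{\re g\circ\pr\ge0}\,\caF_{[0,R)}$. The stalk of this complex at a point $x$ of the fiber is zero unless $(x,\xi)\in\ms(\caF_{[0,R)})$. By \eqref{e:far}, this forces $r(x)<R$, and so $(x,\xi)\in\Lambda$. Since $\xi$ is balanced, Lemma \ref{l:crit} then gives $x=x_0$. This proves \eqref{e:morse}.
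\end{proof}

\begin{cor}\label{c:pure}
There are $L$ equivariant morphisms
\[
\pr_!\caF\longleftarrow{}^pH^0(\pr_!\caF)\longrightarrow\pr_{!*}\caF
\]
whose cones have microsupport disjoint from $\Omega$.
\end{cor}
\begin{proof}
Since $\pr$ is affine, $\pr_!\caF$ lies in perverse degrees $\ge0$ and $\pr_*\caF$ lies in perverse degrees $\le0$ \cite[Section 4.1]{bbd}. This gives the left arrow. Let $\mathcal C$ be the cone in Proposition \ref{p:proper}. By the long exact sequence, ${}^pH^i(\pr_!\caF)$ is a quotient of ${}^pH^{i-1}(\mathcal C)$ for $i>0$, and the kernel of the right arrow is a quotient of ${}^pH^{-1}(\mathcal C)$. The microsupport of a constructible complex is the union of the microsupports of its perverse composition factors, so the corollary follows.
\end{proof}

\subsection{Induced representations}
In this subsection $\xi\in\frh(1)$ is arbitrary. Let $M$ be as in Section \ref{s:not}. In the Zariski closure of $\exp(\R\nu_\xi)$, choose a cocharacter $\kappa$ whose weights on $\frg$ have the same signs as those of $-\nu_\xi$. We may assume that it lifts to our cover. Its image is central in $L_M$, and $L_M$ contains $Z_G(\psi)$.

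Write $S=S^+\oplus S^-$, where $\kappa$ has weights $\ge0$ on $S^+$ and weights $<0$ on $S^-$. The zero weight space is $S_M$. By Lemma \ref{l:weights},
\begin{equation}\label{e:attr}
S^\xi\subset S^+\qquad\text{and}\qquad S^\xi\cap S_M=0 .
\end{equation}
Let $q:S^+\to S_M$ be the projection. For a complex $\caF$ on $S$, write $\caF^M=q_!(\caF|_{S^+})$ for its hyperbolic localization.

Set $f=\re\langle\xi,\cdot\rangle$. This function is $\kappa$ invariant, so it vanishes on the nonzero weight spaces of $\kappa$. Write $\caF_{f\le0}$ and $\caF_{f>0}$ for restrictions extended by zero. Applying $R\Gamma_{f\ge0}$ to the triangle $\caF_{f>0}\to\caF\to\caF_{f\le0}$ gives
\begin{equation}\label{e:van}
R\Gamma_{f=0}(\caF_{f\le0})\simeq(R\Gamma_{f\ge0}\,\caF)_{f=0}.
\end{equation}
For $\caF=\caF_\gamma$, the right side is supported in $S^\xi$, by Lemma \ref{l:crit} and the definition of microsupport.

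The next lemma is a form of the compatibility of hyperbolic localization with vanishing cycles \cite{ri}, and it is close in spirit to \cite{nt}. We give a direct proof.

\begin{lemma}\label{l:hyp}
There are isomorphisms of graded representations of $A_\psi$,
\[
H^*W_\xi(\caF_\gamma)\simeq H^*W_\xi(\caF_\gamma^M),\qquad H^*W_\xi(\caF_{\gamma'})\simeq\chi_\psi(\gamma'),
\]
for $\gamma\in\Xi(K,\caP)$ and $\gamma'\in\Xi(K_M,\caP_M)$. Here $W_\xi$ is taken on $S_M$ for sheaves on $S_M$, and $\chi_\psi(\gamma')$ is placed in degree $0$.
\end{lemma}
\begin{proof}
Put $\caG=(\caF_\gamma)_{f\le0}$. It is constant along the orbits of dilation and of $\kappa(\R_{>0})$. Since $f=f\circ q$ on $S^+$, the first map is the restriction $R\Gamma_c(S,\caG)\to R\Gamma_c(S^+,\caG)$. This map is $Z_G(\psi)$ equivariant, and we must show that $R\Gamma_c(S\setminus S^+,\caG)=0$.

Choose a Hermitian norm for which the joint weight spaces of $\nu$ and $\kappa$ are orthogonal. Write $x=x^++x^-$, and set $Y=\{x\mid\|x^-\|=1\}$. The action of $\kappa$ identifies $S\setminus S^+$ with $Y\times\R_{>0}$. It is therefore enough to show that $R\Gamma_c(Y,\caG|_Y)=0$.

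Let $E_\kappa$ be the vector field of $\kappa$. Since $E$ increases $\|x^-\|$ and $E_\kappa$ decreases it, there is a positive function $c$ on $Y$ such that $E+cE_\kappa$ is tangent to $Y$. This vector field is annihilated by $\ms(\caG|_Y)$. It strictly increases the proper function
\[
\ell:Y\to[0,\infty),\qquad \ell(x)=\|x^+\|^2,
\]
wherever $\ell>0$. By \cite[Propositions 5.4.4, 5.4.5]{ks}, $\ell_*(\caG|_Y)$ is constant on $(0,\infty)$. A constant sheaf on $[0,\infty)$ has no compactly supported cohomology. Hence
\[
R\Gamma_c(Y,\caG|_Y)\simeq R\Gamma_{Y\cap S^-}(Y,\caG|_Y).
\]
The set $S^-\setminus\{0\}$ lies in $\{f=0\}$, and it misses $S^\xi$ by \eqref{e:attr}. So \eqref{e:van} shows that the $!$-restriction of $\caG$ to $S^-\setminus\{0\}$ is zero. By the product structure on $Y\times\R_{>0}$, the right side above vanishes.

For the second isomorphism, put $\caG'=(\caF_{\gamma'})_{f\le0}$. Since dilation contracts $S_M$, we have $R\Gamma_c(S_M,\caG')=R\Gamma_{\{0\}}(S_M,\caG')$. By \eqref{e:attr}, the complex \eqref{e:van} for $\caF_{\gamma'}$ is supported at $0$. So $W_\xi(\caF_{\gamma'})=(R\Gamma_{f\ge0}\,\caF_{\gamma'})_0$. As $S_M$ is a normal slice to the orbit of the base point, this is the normal Morse group at $\xi$.
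\end{proof}

\begin{lemma}\label{l:res}
The complex $\caF_\gamma^M$ is a direct sum of shifts of simple $L_M$ equivariant perverse sheaves. If the shifts are ignored, it is isomorphic to
\[
\bigoplus_{\gamma'}[\Ind\pi(\gamma'):\pi(\gamma)]\;\caF_{\gamma'}.
\]
\end{lemma}
\begin{proof}
Put $\mathcal I=\sigma^*\IC(\gamma)$, which is a shift of $\caF_\gamma$, and set
\[
\caA=\mathcal I^M,\qquad\caB=\bigoplus_{\gamma'}[\Ind\pi(\gamma'):\pi(\gamma)]\;\sigma_M^*\IC(\gamma').
\]
Hyperbolic localization preserves purity \cite{braden}. Applying this on Borel constructions for $L_M$, we see that $\caA$ is a direct sum of shifted simple equivariant perverse sheaves. The same is true of $\caB$, and $\caB$ is even.

There is a triangle $\mathcal T\to\caA\to\mathcal I|_{S_M}$, where $\mathcal T$ is the $!$-direct image of the restriction of $\mathcal I$ to $S^+\setminus S_M$. On this set $\C^\times$ acts through $\kappa$ with finite stabilizers, and the quotient is a weighted projective bundle over $S_M$. Since $\C^\times$ has Euler characteristic zero, the class of $\mathcal T$ in the equivariant Grothendieck group is zero. By \eqref{e:ind}, it follows that $[\caA]=[\caB]$.

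Next we show that $\caA$ is even. Fix $x\in S_M$. The $\C^\times$ equivariant cohomology of $\mathcal T_x$ is computed on a weighted projective space, so it vanishes in large degrees. Thus $H^i_{\C^\times}(\caA_x)=H^i_{\C^\times}(\mathcal I_x)$ for large $i$, and the right side is zero for odd $i$. On the other hand, $\C^\times$ acts trivially on $S_M$ and $\caA$ is a sum of shifted perverse sheaves. Therefore $H^*_{\C^\times}(\caA_x)=H^*(\caA_x)\otimes\C[u]$, with $u$ of degree $2$. Hence $\caA$ is even.

In an even semisimple complex, a simple summand occurs only with shifts congruent modulo $2$ to the dimension of its support. So no cancellation takes place in the Grothendieck group, and the equality $[\caA]=[\caB]$ gives the lemma.
\end{proof}

\subsection{Conormal bundles}
Let $Z=S\times\frh(1)\subset T^*S$. By Lemma \ref{l:crit}, the part of $\Lambda\cap Z$ where the covector is balanced is
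\[
\{(x,\xi)\in\Omega\mid[x,\xi]=0\}.
\]
This is the intersection of $\Omega$ with the union of the conormal bundles $T^*_\caO$ to the $L$ orbits on $\frh(-1)$.

\begin{lemma}\label{l:trans}
Let $\caO$ be as in Theorem \ref{t:main}(c). There is a point $(x_0,\xi)\in T^*_\caO\cap\Omega$, lying in the closure of no other $T^*_{\caO'}$, at which $\Lambda$ is smooth and meets $Z$ transversally.
\end{lemma}
\begin{proof}
Choose $(x_0,\xi)\in T^*_\caO\cap\Omega$ in the closure of no other conormal bundle. The point $(tx_0,\xi)$ has the same properties for every $t>0$. So we may take $x_0$ as close to $0$ as we wish.

Choose a complement $\mathfrak c$ to $\frk\cap\frp$ in $\frk$. The map $(z,x)\mapsto\exp(z)\sigma(x)$ identifies a neighborhood of $0$ in $\mathfrak c\times S$ with an open subset of $\caP$. In these coordinates each $K$ orbit is the product of $\mathfrak c$ with a stratum. Given $a\in\frk\cap\frp$, restrict its vector field to $S$ and project along $\mathfrak c$. The result is a holomorphic vector field $v_a$ near $0\in S$ that is tangent to the strata. It vanishes at $0$, and its linear part is the action of $a$ on the normal space $\frg(\lambda)/(\frk+\frp)$. So its lift to $T^*S$ preserves $\Lambda$, and has value $\pm(0,[a,\xi])$ at $(0,\xi)$.

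We claim that $[\frk\cap\frp,\xi]+\frh(1)=S^*$. Suppose $x\in S$ annihilates the left side. Then $x\in S'$, and $[\xi,x]$ annihilates $\frk\cap\frp$. But $[\xi,x]$ lies in $\frk\cap\bigoplus_{a,b\le0}\frg_{a,b}$, which is dual to $\frk\cap\frp$. So $[\xi,x]=0$, and $x=0$ because $\xi$ is balanced.

Thus there are $k=\dim S'$ of the lifted fields that span a complement to the tangent space of $Z$ at $(0,\xi)$. Composing their flows gives a local isomorphism $Z\times\C^k\to T^*S$ near $(0,\xi)$. It carries $(\Lambda\cap Z)\times\C^k$ onto $\Lambda$. Near $(x_0,\xi)$ the set $\Lambda\cap Z$ is the manifold $T^*_\caO$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
The number $P^\R_{\alpha,\gamma}(1)$ is the total multiplicity of $\rho$ in $H^*W_\xi(\caF_\gamma)$. By Lemmas \ref{l:hyp} and \ref{l:res}, it equals
\[
\sum_{\gamma'}[\Ind\pi(\gamma'):\pi(\gamma)]\,[\chi_\psi(\gamma'):\rho]=[I(\alpha):\pi(\gamma)].
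\]
This proves (a).

By base change and \eqref{e:ft}, we have $W_\xi(\caF_\gamma)[d]=\FT(\pr_!\caF_\gamma)_\xi$. If $\xi$ is balanced, Corollary \ref{c:pure} identifies this stalk, compatibly with $A_\psi$, with
\[
\FT(\pr_{!*}\caF_\gamma)_\xi=\bigoplus_\tau m(\gamma,\tau)\,\per(\hat\tau)_\xi .
\]
Taking $\rho$-isotypic parts gives \eqref{e:mainp}. Setting $v=1$ and using (a) gives \eqref{e:mainc}.

For (c), take $(x_0,\xi)$ as in Lemma \ref{l:trans}. Since $\Lambda$ is smooth at this point, it coincides nearby with the conormal bundle of the stratum through $x_0$, which is $\sigma^{-1}(Q_\caO)$. Choose $g$ as in Proposition \ref{p:proper} so that the graph of $dg$ is transverse to $T^*_\caO$ at $(x_0,\xi)$.

The graph of $d(g\circ\pr)$ lies in $Z$. By Lemma \ref{l:trans}, a vector tangent both to this graph and to $\Lambda$ is tangent to $T^*_\caO$. It is then also tangent to the graph of $dg$, so it is zero. Thus the graph of $d(g\circ\pr)$ is transverse to $\Lambda$, and the right side of \eqref{e:morse} has dimension $m^\mic_{Q_\caO}(\per(\gamma))$. By Corollary \ref{c:pure}, the left side has dimension $m^\mic_\caO(\pr_{!*}\caF_\gamma)$. Now \eqref{e:mainm} follows from \eqref{e:theta}.\qed

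\section{the case of $\GL(12)$}\label{s:gl12}

Regard $\GL(n,\C)$ as a real group, and take $\phi_0=1$. Then $H=\GL(n,\C)$, and the $I(\alpha)$ are the representations induced from characters $\prod_i|\det|^{s_i}$, $s_i\in\R$, of Levi subgroups. Over a $p$-adic field $F$, the same data define representations that decompose with the coefficients of \eqref{e:mainc}, by Remark \ref{r:padic}. The next result therefore shows that \eqref{e:mainc} cannot hold for all $\alpha$, however the representations $\Theta(\tau)$ are chosen.

\begin{prop}
Consider a homomorphism from the Grothendieck group of $\GL(12,F)$ to that of $\GL(12,\C)$ which matches the representations induced from the characters $\prod_i|\det|^{s_i}$, $s_i\in\R$. It sends some irreducible representation to a class that is not the class of a representation.
\end{prop}
\begin{proof}
For integers $a\le b$, let $Z_{a,b}$ be the unramified character of $\GL(b-a+1)$ with exponents $a,a+1,\dots,b$. Products will denote parabolic induction. Over $F$, the twisted Steinberg representation $D_{a,b}$ with the same exponents has class
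\begin{equation}\label{e:st}
D_{a,b}=\sum(-1)^{b-a+1-k}\,Z_{a_1,b_1}\cdots Z_{a_k,b_k},
\end{equation}
where the sum is over all subdivisions of $\{a,\dots,b\}$ into consecutive intervals. By \cite{z1},
\[
X=D_{1,6}D_{2,7}-D_{1,7}D_{2,6}
\]
is the class of an irreducible representation of $\GL(12,F)$.

Over $\C$, let $x_{a,b}$ be the character $z^a\bar z^b$ of $\C^\times$, for $a,b\in\Z$. Monomials in the $x_{a,b}$ are classes of principal series. They form a basis of the Grothendieck group at infinitesimal characters with integer coordinates. The Kazhdan-Lusztig character formula says that each irreducible class there is a Kazhdan-Lusztig immanant of a matrix $(x_{a_i,b_j})$, with $a_1\le\dots\le a_n$ and $b_1\le\dots\le b_n$. In particular, $Z_{a,b}=\det(x_{i,j})_{a\le i,j\le b}$. These immanants are nonnegative on totally nonnegative matrices \cite{rs}.

Evaluate at $x_{a,b}=e_{2+b-a}(1,1,1,4)$, where $e_k$ is the elementary symmetric function. This is a shift of the Toeplitz matrix of $(1+t)^3(1+4t)$, so it is totally nonnegative. Hence the class of every representation has a nonnegative value.

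Let $m=b-a+1$. By the Jacobi-Trudi identity, $Z_{a,b}$ has the value $c_m=s_{(m,m)}(1,1,1,4)$. The Schur functions $s_{(m,m)}$ are the characters of the graded pieces of the coordinate ring of the Pl\"ucker quadric in $\Lambda^2\C^4$. Thus
\[
C(t)=\sum_m c_mt^m=\frac{1-4t^2}{(1-t)^3(1-4t)^3}.
\]
By \eqref{e:st}, the image of $D_{a,b}$ has the value $d_m$, where
\[
\sum_m d_mt^m=\frac1{C(-t)}=\frac{(1+t)^3(1+4t)^3}{1-4t^2}.
\]
The coefficients $d_0,\dots,d_7$ are $1,15,91,305,712,1460,2912,5840$. The image of $X$ therefore has the value $2912^2-1460\cdot5840=-46656$, which is negative.
\end{proof}

This test matrix was suggested by the counterexamples of Br\"and\'en and Chasse \cite{bc} to a conjecture of McNamara and Sagan on P\'olya frequency sequences.

\section{consequences for abv micro-packets}\label{s:abv}

For a $K$ orbit $Q$, the micro-packet $\Pi_\R(Q)$ consists of the $\pi(\gamma)$ with $m_Q^\mic(\per(\gamma))\ne0$ \cite[Definition 19.15]{abv}. For an $L$ orbit $\caO$ on $\frh(-1)$, the $p$-adic micro-packet $\Pi_F(\caO)$ consists of the $\tau$ with $m^\mic_\caO(\per(\tau))\neq0$ \cite{vogan}. Every term in \eqref{e:mainm} is nonnegative, so we obtain the following.

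\begin{cor}\label{c:packet}
If $\caO$ has a balanced conormal vector, then $\Pi_\R(Q_\caO)$ is exactly the set of constituents of the $\Theta(\tau)$ with $\tau\in\Pi_F(\caO)$.\qed
\end{cor}

For the zero orbit we can also keep track of the component group.

\begin{cor}\label{c:arthur}
Let $\psi$ be any bounded Arthur parameter over $\R$. Let $\phi$ be its Langlands parameter and $\xi$ its nilpositive element. For an irreducible representation $\rho$ of $A_\psi$, define $\tau_\rho$ by $\hat\tau_\rho=(\xi,\rho)$. Then the $\rho$-isotypic part $\pi_G(\psi,\rho)$ of the Arthur packet is $\Theta(\tau_\rho)$.
\end{cor}
\begin{proof}
Here $\nu=h_\xi/2$. So $M=G$, $\xi$ is balanced, and $L\cdot\xi$ is open in $\frh(1)$. Hence only $\tau_\rho$ contributes to \eqref{e:mainc}, and its coefficient is $1$.
\end{proof}

By Remark \ref{r:padic}, the $\tau_\rho$ form an anti-tempered packet for the $p$-adic group with dual group $H$. Take the split inner class and $\phi_0=1$. Then Corollary \ref{c:arthur} says that $\Theta$ carries each basic Arthur packet of Ciubotaru, Mason-Brown and Okada \cite{cmo} onto the real special unipotent packet with the same parameter. This holds in every type. The other unipotent packets, with $\phi_0(\C^\times)=1$ and $\phi_0(j)$ of order two, come in the same way from the centralizer of $\phi_0(j)$.

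Finally, let $(\iota_1,\iota_2):\SL(2,\C)\times\SL(2,\C)\to H$ be a $p$-adic Arthur parameter, with neutral elements $h_1$ and $h_2$. Take $\nu=(h_1+h_2)/2$. Let $x\in\frh(-1)$ be the nilnegative element of $\iota_1$, let $\xi\in\frh(1)$ be the nilpositive element of $\iota_2$, and let $\caO=L\cdot x$. Let $\delta:W_\R\to\SL(2,\C)$ be the parameter of the discrete series of weight two, and set
\[
\psi_\R(w,g)=\phi_0(w)\,\iota_1(\delta(w))\,\iota_2(g).
\]
Let $c\in\iota_1(\SL(2,\C))$ be a Cayley transform. The points $\exp(x)P$ and $cP$ are conjugate under the diagonal torus of $\iota_1$, which lies in $K$. The pair $(y,\Ad(c)\lambda)$ is the Langlands parameter of $\psi_\R$. Thus $\Pi_\R(Q_\caO)$ is the Arthur packet of $\psi_\R$.

If $\xi$ is balanced, Corollary \ref{c:packet} now shows that $\Theta$ carries the $p$-adic Arthur packet $\Pi_F(\caO)$ onto this real Arthur packet. By the unitarity theorem of \cite{aimv}, $\Theta(\tau)$ is then unitary for every $\tau\in\Pi_F(\caO)$. In the setting of Example \ref{ex:split}, the hypothesis says that $\frg$ has no summand $\mathrm{Sym}^a\boxtimes\mathrm{Sym}^b$ under $(\iota_1,\iota_2)$ with $a-b\in\{6,8,10,\dots\}$.

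\end{document}
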